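# Sharp interpolation on locally Stein Riemann domains, and a counterexample to the union problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kusakabe and Ohsawa proved that, on an $n$-dimensional nonsingular locally Stein Riemann domain, $n$-forms twisted by $\mathcal O(m)$ interpolate $k$-jets when $m\ge p(n+k)+1$. We prove that the optimal bound is $m\ge n+p(k+1)$. This follows from a criterion that depends on the configuration of points and allows singular domains, varying jet orders and data on infinite fibers. We also answer the union problem for Stein spaces negatively, in a normal Stein threefold with one singular point. In dimension four we construct a single open set that is a counterexample to both the union problem and the Levi problem.

## 1. Known and new results

### 1.1. Interpolation

We use the setting of [KO]. Let $Y$ be a reduced complex space of pure dimension $n\ge1$, with a smooth plurisubharmonic (psh) exhaustion function $\varphi_0$ and an injective holomorphic immersion $\iota\colon Y\to\mathbb P^N$. Let $\pi\colon X\to Y$ be a *locally Stein Riemann domain*: $X$ is connected, reduced and of pure dimension $n$, the fibers of $\pi$ are discrete, and $Y$ is covered by open sets with Stein preimages. We omit pullbacks by $\iota$ and $\pi$ from the notation.

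Two points of $Y$ lie in the same *class* if every smooth psh function takes the same value at them. Classes are compact. A set $S\subset X$ is *finite over $Y$* if it has finitely many points over each compact set.

The best previous result is the following.

**Theorem** ([KO, Theorem 1.1]). *Let $X$ be nonsingular, let $L$ be a semipositive hermitian line bundle on $X$, and let $S$ be finite over $Y$. Suppose that each class contains at most $p$ points of $\pi(S)$. If $m\ge p(n+k)+1$, then sections of $K_X\otimes L\otimes\mathcal O(m)$ take arbitrary $k$-jets on $S$, with zero $k$-jets on $\pi^{-1}(\pi(S))\setminus S$.*

That bound is shown in [KO] to be sharp for $p=1$.

From now on $X$ is only assumed **normal**, and $L$ is a line bundle on $X_{\rm reg}$ with a smooth semipositive metric. Give $\mathcal O(1)$ the Fubini–Study metric. For a section $s$ of $K_{X_{\rm reg}}\otimes L\otimes\mathcal O(m)$, the expression $|s|^2$ is a density that requires no metric on $X$. We use three spaces of holomorphic sections of this bundle:

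- $\mathcal H_m(U)$ is the Hilbert space of square integrable sections on $\pi^{-1}(U)\cap X_{\rm reg}$, for $U\subset Y$ open.
- $\mathcal H_{m,y}=\varinjlim_{U\ni y}\mathcal H_m(U)$ is the $\mathcal O_{Y,y}$-module of their germs along $\pi^{-1}(y)$.
- $H_m$ is the Fréchet space of sections on $X_{\rm reg}$ that lie in $\mathcal H_m(U)$ for every $U\Subset Y$.

Let $Z\subset Y$ be a closed zero-dimensional subspace, possibly infinite and nonreduced, with ideal $\mathcal J$. Its part $Z_c$ on a class $c$ is a finite scheme. Call a finite subscheme $T$ of a projective space *$d$-independent* if forms of degree $d$ restrict onto $H^0(T,\mathcal O(d))$.

Define $m(Z,c)$ as the least value of $r+d+1$, with $r,d\ge0$, for which there are linear forms $g=(g_0,\dots,g_r)$ without common zero on $c$ such that $\iota(Z_c)\subset\mathbb P^N$ or the image scheme $g(Z_c)\subset\mathbb P^r$ is $d$-independent.

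**Theorem A.** *If $m\ge m(Z,c)$ for every class $c$ meeting $Z$, then the map*
$$H_m\longrightarrow\prod_{y\in Z}\mathcal H_{m,y}/\mathcal J_y\mathcal H_{m,y}$$
*is surjective.*

**Corollary 1.** *Let $X$ be nonsingular and $S$ finite over $Y$. Choose integers $k_y\ge0$ for $y\in\pi(S)$, and define $Z$ by the ideals $\mathfrak m_y^{k_y+1}$.*

*(a) If $m\ge m(Z,c)$ for every class meeting $Z$, then sections of $K_X\otimes L\otimes\mathcal O(m)$ take arbitrary $k_{\pi(x)}$-jets at the points $x\in S$, with zero jets of the corresponding orders on $\pi^{-1}(\pi(S))\setminus S$.*

*(b) One has $m(Z,c)\le n+\sum_{y\in c\cap\pi(S)}(k_y+1)$. In particular, the theorem of Kusakabe and Ohsawa holds for*
$$m\ge n+p(k+1).$$

*(c) This bound is optimal for all $n,p,k$. If $X=Y=\mathbb P^r\times\mathbb C^{n-r}$ with the Segre embedding and $L$ is trivial, the condition in (a) is necessary for every $S$ and all $k_y$.*

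The uniform gain is $(n-1)(p-1)$. Part (a) gains more when the points are in general position or the classes have small dimension.

Colțoiu and Joița asked whether holomorphic functions separate the points of every locally Stein unramified domain over a Stein space. This was answered for nonsingular $X$ in [KO, Corollary 1.2]. We extend the answer to log terminal singularities.

**Corollary 2.** *Let $\pi\colon X\to Y$ be a locally Stein unramified Riemann domain over any Stein space, and suppose that $X$ has log terminal singularities. Then holomorphic functions interpolate jets of arbitrary, possibly unbounded, orders on every set finite over $Y$.*

### 1.2. The union problem

The union problem asks whether an increasing union of Stein open subsets of a Stein space is Stein ([Siu, Question (5.5)], [FN, §1.2], [Col, Question 2]). The answer is yes in Stein manifolds [DG]. Without an ambient Stein space, Fornæss gave a counterexample [For].

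The closest previous result is [KO, Theorem 1.5(b)], a holomorphically separable non-Stein increasing union of Stein threefolds. It is not known to be an open subset of a Stein space. The union problem is listed as open in [KO] and [Wat], and in [Col] even for isolated singularities.

**Theorem B.** *There are a normal Stein threefold $Y$ with exactly one singular point and a connected open set $D\Subset Y$, contained in $Y_{\rm reg}$, that is an increasing union of Stein open sets and is not Stein.*

In particular, the positive answer for isolated singularities asserted in [Ala, Theorem 3] is false.

Kusakabe and Ohsawa also found a non-Stein, locally Stein open subset of a normal Stein fourfold [KO, Theorem 1.7]. Their example contains a compact set with no Stein neighborhood, so it is not an increasing union of Stein open sets. We show that even the two hypotheses together do not imply Steinness.

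**Theorem C.** *There are a normal Stein fourfold $Y$ and a connected open set $W\Subset Y$, contained in $Y_{\rm reg}$, that is locally Stein in $Y$, is an increasing union of Stein open sets, and is not Stein.*

We do not settle the Levi problem for open subsets in dimension three, the union problem in dimension two, or the separation question for arbitrary singularities.

Sections 2, 3 and 4 are independent, and each has its own notation.

## 2. Proof of Theorem A

Working on a dense Stein open set, and localizing weights by psh functions, are ideas from [KO]. The new step is to interpolate in a very large degree and then lower the degree by Skoda division. This is an analytic version of Castelnuovo–Mumford regularity.

We use three standard results. Here $\Omega$ is a Stein manifold of dimension $n$ and $M$ is a smooth hermitian line bundle on it.

**(L2)** [Dem, VIII, Theorem 6.5]. Suppose that the curvature of $M$ is at least a Kähler form $\omega$. Then every $\bar\partial$-closed, square integrable, $M$-valued $(n,1)$-form $v$ equals $\bar\partial h$ for some $h$ with $\|h\|\le\|v\|_\omega$.

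**(Div)** [Sko], [Dem, VIII, §9]. Let sections $g_0,\dots,g_r$ generate a line bundle $Q$. Give $Q$ the metric $|\cdot|^2/\sum|g_i|^2$, with curvature $\omega_g$. If the curvature of $M$ is at least $(r+\frac12)\omega_g$, then every square integrable holomorphic section $s$ of $K_\Omega\otimes M\otimes Q$ equals $\sum g_is_i$, with $s_i$ holomorphic and $\sum\|s_i\|^2\le(2r+1)\|s\|^2$.

**(Ext)** [Dem, VIII, Lemma 7.3]. On a manifold, locally square integrable holomorphic sections extend across nowhere dense analytic sets.

In (L2) and (Div) we take the solution of least norm, which depends linearly on the data.

### 2.1. Preparations

**Lemma 2.1.** *There is a dense Stein open set $X^0\subset X_{\rm reg}$, obtained by successively removing nowhere dense analytic sets, on which $\pi$ is a local biholomorphism into $Y_{\rm reg}$.*

*Proof.* Choose a linear form $\ell$ that vanishes identically on no component of $Y$. Then $\varphi_0-\log|\ell|^2$ is a strictly psh exhaustion of $\{\ell\ne0\}$, so this set is Stein [N2]. Remove from it the zeros of a holomorphic function that vanishes on the singular locus but on no component. This leaves a Stein manifold $Y^0$. Let $X^0$ be the set of points over $Y^0$ where $\pi$ is locally biholomorphic. By Docquier–Grauert [DG], it suffices to show that $X^0\to Y^0$ is locally Stein.

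Let $U\subset Y^0$ be a coordinate ball with $\pi^{-1}(U)$ Stein. Let $\Omega$ be a component of $X^0\cap\pi^{-1}(U)$, and let $j\colon\Omega\to\tilde\Omega$ be its envelope of holomorphy, a Stein unramified domain over $U$. Holomorphic maps into Stein spaces extend to envelopes, so the inclusion extends to a map $e\colon\tilde\Omega\to\pi^{-1}(U)$ over $U$.

Locally $e$ is a section of $\pi$, so its image germ is an $n$-dimensional submanifold of $X$. Since $X$ is locally irreducible, this is the whole germ of $X$. Thus $e$ maps into $X^0$, and hence into $\Omega$. We have $ej=\mathrm{id}$, and $je=\mathrm{id}$ by the identity theorem. So $\Omega$ is Stein. ∎

Discard the points of $Z$ outside $\overline{\pi(X)}$, since $\mathcal H_{m,y}=0$ there. This does not increase $m(Z,c)$.

As in [KO, Lemma 2.4], choose smooth psh functions $w_1,w_2,\dots$ that separate the classes meeting $Z$, and put $\varphi=\varphi_0+\sum\epsilon_ie^{w_i}$. If $0\le\epsilon_i\le\delta_i$ and the $\delta_i$ decrease fast enough, $\varphi$ is a continuous exhaustion that is smooth and psh on $Y_{\rm reg}$ and constant on classes. For almost every $(\epsilon_i)$, it takes distinct values on the classes meeting $Z$. Fix such a $\varphi$, and write $\|s\|_t$ for the norm in $\mathcal H_m(\{\varphi<t\})$.

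### 2.2. One class

**Proposition 2.2.** *Let $c$ be a class meeting $Z$, and let $t<\varphi(c)$. There are an arbitrarily small neighborhood $U$ of $Z_c$, a Hilbert space $\mathcal R$, and a bounded linear map $\nu\colon\mathcal R\to\mathcal H_m(U)$ with the following properties.*

*(i) Every value of $\nu$ has germ in $\mathcal J_y\mathcal H_{m,y}$ at each $y\in Z_c$.*

*(ii) For every $\epsilon>0$ there is a continuous linear map $(E,E')\colon\mathcal H_m(U)\to H_m\times\mathcal R$ with*
$$Ea|_U-\nu E'a=a,\qquad\|Ea\|_t\le\epsilon\|a\|.$$

*Proof.* Take $g,r,d$ realizing $m(Z,c)$. After a linear change of the $g_i$, we may assume $g_0\ne0$ on $Z_c$. Let $\omega$ be the Fubini–Study form and $|g|$ the pointwise Fubini–Study norm of $g$, so that $i\partial\bar\partial\log|g|^2=\omega_g-\omega$.

For $y\in Z_c$, let $\zeta^y$ be affine coordinates on $\{g_0\ne0\}\subset\mathbb P^N$ centered at $y$. Put $\psi=\sum_y\log|\zeta^y|^2$. Fix an integer $\mu\ge N$ with $\mathfrak m_y^{\mu-N}\subset\mathcal J_y$ for all $y\in Z_c$.

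Remove from $X^0$ the set $\{g_0=0\}$ and, for each $y\in Z_c$, the preimage of a hyperplane through $y$ that does not contain $\pi(X)$. The result $\Omega$ is Stein, and all weights below are smooth on it.

**Step 1: a localized pole.** By compactness of the level sets of $\varphi_0$, there is a finite tuple $u=(u_1,\dots,u_l)$ of smooth psh functions, with $u_1=\varphi_0$, such that $g\ne0$ on $\{u=u(c)\}$. Choose a cutoff $\lambda_1$ on $\mathbb R^l$, equal to $1$ near $u(c)$, such that $g\neq0$ on the compact set $u^{-1}(\operatorname{supp}\lambda_1)$. Choose a cutoff $\lambda_2$ on $\mathbb P^r$, supported in $\{g_0\ne0\}$ and equal to $1$ near $g(Z_c)$.

Then $\lambda=\lambda_1(u)\lambda_2(g)\ge0$ has compact support in $\{g_0\ne0\}$ and equals $1$ near $Z_c$. Put $v=\sum e^{u_i}$ and $\beta=\omega_g+i\partial\bar\partial v$. The chain rule gives
$$\pm i\partial\bar\partial\lambda\le C\beta,\qquad i\partial\lambda\wedge\bar\partial\lambda\le C\beta .$$
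The function $\psi$ is psh, and both $\psi$ and $|d\psi|_\omega$ are bounded on $\operatorname{supp}d\lambda$. By the Cauchy–Schwarz inequality, there is $A>0$ with
$$i\partial\bar\partial(\mu\lambda\psi)\ge-\tfrac14\omega-A\beta\quad\text{on }\Omega.\tag{1}$$

For $k\ge1$ and $\tau\ge0$, multiply the metric of $L\otimes\mathcal O(k)$ by
$$|g|^{1-2k}e^{-Av-\tau(\varphi-t)},$$
and denote the resulting $L^2$ norm by $\|\cdot\|_{k,\tau}$. The new curvature is at least
$$\tfrac12\omega+(k-\tfrac12)\omega_g+A\,i\partial\bar\partial v.\tag{2}$$

**Step 2: interpolation in high degree.** Let $U\Subset\{g_0\neq0\}$ be a union of small Stein neighborhoods of the points of $Z_c$, with disjoint closures. Arrange that $\lambda=1$ and $\varphi\ge t+\eta$ on $U$, for some $\eta>0$. Let $\theta$ be a cutoff supported in $U$ and equal to $1$ near $Z_c$. Fix an integer $k\ge\max(m,A+1)$.

For $a\in\mathcal H_m(U)$, solve $\bar\partial h=\bar\partial\theta\wedge g_0^{k-m}a$ on $\Omega$ by (L2), with the additional weight $e^{-\mu\lambda\psi}$. By (1) and (2), the curvature is at least $\omega/4$. Since $|\bar\partial\theta|_\omega$ is bounded,
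$$\|he^{-\mu\lambda\psi/2}\|_{k,\tau}^2\le Ce^{-\tau\eta}\|a\|^2,$$
with $C$ independent of $\tau$. The section $s=\theta g_0^{k-m}a-h$ is holomorphic. As $\lambda\psi$ is bounded above, we get
$$\|s\|_{k,\tau}^2\le Ce^{-\tau\eta}\|a\|^2,\qquad\int_{\pi^{-1}(U)}|g_0^{m-k}s-a|^2e^{-\mu\psi}\le C_\tau\|a\|^2.\tag{3}$$

**Step 3: lowering the degree.** By (2), we can apply (Div) with $M=L\otimes\mathcal O(j)$ and $Q=\mathcal O(1)$ whenever $j\ge r+1$. Doing so for $j=k-1,\dots,r+1$ gives
$$s=\sum_{|\alpha|=k-r-1}g^\alpha s_\alpha,\qquad\sum_\alpha\|s_\alpha\|^2_{r+1,\tau}\le Ce^{-\tau\eta}\|a\|^2.\tag{4}$$
By (Ext), $s_\alpha\in H_{r+1}$.

Since $m-r-1\ge d$, either version of $d$-independence provides forms $P_\alpha$ of degree $m-r-1$ such that
$$f_\alpha=\frac{P_\alpha}{g_0^{m-r-1}}-\frac{g^\alpha}{g_0^{k-r-1}}$$
vanishes on the scheme $Z_c$. Define $Ea=\sum P_\alpha s_\alpha$. By (4), $E$ is continuous into $H_m$.

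On $\{\varphi<t\}$ we have $e^{-\tau(\varphi-t)}\ge1$. Hence $\|Ea\|_t^2\le Ce^{-\tau\eta}\|a\|^2$, with $C$ independent of $\tau$. For large $\tau$ this is the estimate in (ii).

**Step 4: the error.** Over $U$ we have
$$Ea-a=b+\sum f_\alpha b_\alpha,\qquad b=g_0^{m-k}s-a,\quad b_\alpha=g_0^{m-r-1}s_\alpha.$$
Let $\mathcal R$ be the Hilbert space of all tuples $(b,(b_\alpha))$ of elements of $\mathcal H_m(U)$ for which $\int|b|^2e^{-\mu\psi}+\sum\|b_\alpha\|^2$ is finite. Put $\nu(b,(b_\alpha))=b+\sum f_\alpha b_\alpha$. Neither $\mathcal R$ nor $\nu$ depends on $\tau$. By (3) and (4), the displayed tuple defines a bounded map $E'$. This proves (ii).

For (i), the terms $f_\alpha b_\alpha$ lie in $\mathcal J_y\mathcal H_{m,y}$ by construction. Over a Stein neighborhood of $y$, the section $b$ is square integrable with weight $|\zeta^y|^{-2\mu}$. Apply (Div) to the $N$ functions $\zeta^y_i$, with $Q$ trivial and with weights $|\zeta^y|^{-2j}$ on $M=L\otimes\mathcal O(m)$, for $j=\mu-1,\dots,N$. Together with (Ext), this gives $b\in\mathfrak m_y^{\mu-N}\mathcal H_{m,y}\subset\mathcal J_y\mathcal H_{m,y}$. ∎

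### 2.3. All classes

Enumerate the classes meeting $Z$ and choose numbers $t_j$ so that
$$t_0<\varphi(c_1)<t_1<\varphi(c_2)<\cdots.$$
If there are infinitely many classes, then $t_j\to\infty$. Apply Proposition 2.2 to $c_j$ and $t_{j-1}$. Choose $U_j\Subset\{\varphi<t_j\}$ so small that the prescribed germs are represented by some $a_j\in\mathcal H_m(U_j)$.

On the Fréchet space $\mathbf H=H_m\times\prod\mathcal R_j$, put
$$|(s,\rho)|_j=\|s\|_{t_j}+\sum_{i\le j}\|\rho_i\|,\qquad T_j(s,\rho)=s|_{U_j}-\nu_j\rho_j.$$
Then $\|T_j\xi\|\le C_j|\xi|_j$. For each $\epsilon>0$, the proposition gives a continuous linear right inverse $S$ of $T_j$ with $|Sa|_{j-1}\le\epsilon\|a\|$.

We claim that one can also require $T_iS=0$ for all $i<j$. Assume this for smaller indices. Solving a triangular system shows that $T_{<j}=(T_i)_{i<j}$ has a continuous linear right inverse $S_{<j}$, which we fix. Put $S'=(1-S_{<j}T_{<j})S$. Then
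$$T_{<j}S'=0,\qquad\|T_jS'-1\|\le C\epsilon,\qquad|S'a|_{j-1}\le C\epsilon\|a\|,$$
with $C$ independent of $\epsilon$. For small $\epsilon$, the map $S'(T_jS')^{-1}$ proves the claim.

We can therefore choose $\xi_j\in\mathbf H$ successively, with
$$T_i\xi_j=0\ \ (i<j),\qquad T_j(\xi_1+\dots+\xi_j)=a_j,\qquad|\xi_j|_{j-1}\le2^{-j}.$$
The sum $(s,\rho)=\sum\xi_j$ converges, and $s|_{U_j}-a_j=\nu_j\rho_j$ for all $j$. By Proposition 2.2(i), this proves Theorem A. ∎

### 2.4. The corollaries

*Proof of Corollary 1.* (a) For $x\in S$ and a small neighborhood $U$ of $y=\pi(x)$, there is an arbitrarily small neighborhood of $x$ that is open and closed in $\pi^{-1}(U)$ and contains no other point over $y$ [KO, Lemma 2.1]. Take local sections with the prescribed jets on these neighborhoods, and zero elsewhere. This defines germs in $\mathcal H_{m,y}$. Apply Theorem A, and note that elements of $\mathfrak m_y^{k_y+1}\mathcal H_{m,y}$ have zero $k_y$-jets along $\pi^{-1}(y)$.

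(b) Successive generic hyperplanes lower the dimension of $Y$. So some $n+1$ linear forms have no common zero on $Y$, and we may take $r=n$.

For $y\in Z_c$ and each other point $y'\in Z_c$, choose a linear form $\ell_{y'}$ vanishing at $y'$ but not at $y$. The products of $\prod_{y'\ne y}\ell_{y'}^{k_{y'}+1}$ with forms of degree $k_y$ give arbitrary $k_y$-jets at $y$ and vanish on the rest of $Z_c$. So we may take $d=\sum(k_y+1)-1$.

(c) The classes are the sets $\mathbb P^r\times\{t\}$, and $K_X\otimes\mathcal O(m)$ restricts to $\mathcal O(m-r-1)$ on them. The projection $g$ to $\mathbb P^r$ is given by linear forms. If interpolation holds, restriction to a class shows that $m\ge r+1$ and that $g(Z_c)$ is $(m-r-1)$-independent. Hence $m\ge m(Z,c)$.

For $p$ collinear points of $\mathbb P^n$, restriction to the line shows that interpolation of $k$-jets requires $m-n\ge p(k+1)$. ∎

*Proof of Corollary 2.* For each $q\ge1$, choose countably many global sections $\sigma_{q,i}$ generating the coherent sheaf $\mathcal Hom((\Omega_Y^n)^{\otimes q},\mathcal O_Y)$. After multiplying them by small constants,
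$$dV=\Bigl(\sum_q\bigl(\textstyle\sum_i|\sigma_{q,i}|^2\bigr)^{1/q}\Bigr)^{-1}$$
is a smooth volume form on $Y_{\rm reg}$. It defines a semipositive metric on $L=K_{X_{\rm reg}}^{-1}$.

Near a log terminal point, some multiple $qK_X$ has a generator $\Theta$, and $|\Theta|^{2/q}$ is locally integrable. There $dV\le C|\Theta|^{2/q}$. So every germ of a holomorphic function is a square integrable section of $K\otimes L$. Conversely, holomorphic sections of $K\otimes L$ extend to holomorphic functions on $X$, by normality.

As in [KO, §3.2], replace $Y$ by its image under a proper injective holomorphic map to $\mathbb C^{2n+1}$ [N1]. Then $\pi$ remains locally Stein, and the linear form $g_0$ at infinity trivializes $\mathcal O(1)$. Taking $r=d=0$ gives $m(Z,c)=1$ for every $Z$. Now argue as in Corollary 1(a). ∎

## 3. Proof of Theorem B

We glue two ends of an affine threefold by a Hénon-type map, in the manner of Kato's construction [Kat], and contract the resulting compact curve. The open set is cut out by Green functions like those of [HO]. As in [For], convexity fails because of a discrete sequence of curves whose boundaries stay in a compact set.

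We use Narasimhan's theorem [N2]: a complex space with a continuous strictly psh exhaustion is Stein. If the exhaustion is strictly psh only outside a compact set, the space is holomorphically convex, and contracting its maximal compact analytic subset gives a Stein space.

### 3.1. The gluing map

Put $R=10^5$ and $\epsilon=R^{-3}$. The hypersurface
$$\mathcal U=\{(w,x,y,z)\in\mathbb C^4:(x^3-z)w=\epsilon(x^4-y^4)\}$$
is singular only at the origin, so it is normal. Define
$$f(x,y,z)=\bigl(y,\ z,\ y^3-\epsilon(y^4-z^4)x\bigr),\qquad F(w,x,y,z)=\bigl(1/x,\ f(x,y,z)\bigr).$$
Then $F$ is a birational self-map of $\mathcal U$, with inverse
$$F^{-1}(w,x,y,z)=\Bigl(\epsilon\,\frac{w^{-4}-x^4}{w^{-3}-y},\ \frac1w,\ x,\ y\Bigr).$$

For small $\delta>0$, let
$$B=\mathcal U\cap\{|x|<R,\ |w|<\tfrac12,\ |y|<\delta,\ |z|<\delta\}.$$
It has two collars, $O=B\cap\{|x|>2\}$ and $I=B\cap\{|w|>1/R\}$. The curve $\tilde C=B\cap\{y=z=0\}$ consists of the two disks $\{x=0\}$ and $\{w=\epsilon x\}$, which meet at the origin.

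Below, $o(\cdot)$ refers to $(y,z)\to0$, uniformly on the closures of the sets considered. On $O$ we have $w=\epsilon x+o(1)$. On $I$, the identity $x^3(w-\epsilon x)=zw-\epsilon y^4$ gives $x=o(1)$. So the collars have disjoint closures. Moreover, $F$ maps a neighborhood of $\tilde C\cap O$ in $O$ biholomorphically onto a neighborhood of $\tilde C\cap I$ in $I$.

### 3.2. An invariant psh function

Define polynomials
$$e_1=w/\epsilon-x,\qquad e_2=x^2e_1-z,\qquad e_3=x(y^4+xz)e_1-z^2.$$
On $\mathcal U$, with $q=x^3-z$, they satisfy
$$qe_1=xz-y^4,\qquad qe_2=z^2-x^2y^4,\qquad qe_3=z^3-xy^8.\tag{5}$$
Put
$$m=\max(|z|,|y|^4),\qquad A_1=\max(|e_1|,|xe_1|,|e_2|),\qquad A_2=\max(m|e_1|,|e_3|).$$
For $P=(w,x,y,z)$, define
$$\phi(P)=A_1A_2\cdot(m\circ f)\cdot\max\bigl(1,\,20\epsilon^{-2}|x|^{1/2}\bigr)\cdot\exp(\epsilon\|P\|^2).$$

Each factor has psh logarithm, and the logarithm of the last is strictly psh. So $\phi$ is continuous, and strictly psh where it is positive.

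On $\overline B$, the function $\phi$ vanishes exactly where $y=z=0$. Indeed, this is the zero set of both $m$ and $m\circ f$. If $m\ne0$ and $A_1A_2=0$, then $e_1=z=0$, and (5) gives $y=0$, a contradiction.

**Lemma 3.1.** *For small $\delta$, on $\overline O\setminus\{y=z=0\}$ we have $\phi>\phi\circ F$ where $|x|\le4$, and $\phi<\phi\circ F$ where $|x|\ge R/2$.*

*Proof.* On $O$ we have $q=x^3(1+o(1))$, so (5) gives
$$|x|A_1=\max(|z-y^4/x|,\ |y|^4)+o(m),$$
$$|x|^2A_2=\max(m|z-y^4/x|,\ |y|^8)+o(m^2).$$
Since $|x|\ge2$, the first maximum lies in $[m/2,3m/2]$ and the second in $[m^2/2,3m^2/2]$.

On $I$ we have $x=o(1)$. Hence $|e_1|=\epsilon^{-1}|w|(1+o(1))$, $e_2=o(1)$ and $e_3=o(m)$. Therefore
$$A_1A_2=m\,\epsilon^{-2}|w|^2(1+o(1))\quad\text{on }I,$$
and the factor $\max(1,20\epsilon^{-2}|x|^{1/2})$ equals $1$ there.

Write $f^2(x,y,z)=(z,z',z'')$. Then $z'=y^3+O(m)$, so $|z'|^4=|y|^{12}+o(m^3)$. Also $z''=z^3-\epsilon(z^4-z'^4)y=z^3+o(m^3)$. Thus
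$$m\circ f^2=m^3(1+o(1)).$$

The exponential factor lies in $[1,1.01]$. Up to this factor and a factor $1+o(1)$, on $O$ we now have
$$\phi=20\epsilon^{-2}\kappa_0\,m^3(m\circ f)|x|^{-5/2},\qquad\phi\circ F=\epsilon^{-2}m^3(m\circ f)|x|^{-2},$$
where $\frac14\le\kappa_0\le\frac94$. So $\phi/(\phi\circ F)=20\kappa|x|^{-1/2}$ with $\frac15\le\kappa\le3$. This ratio is at least $2$ for $|x|\le4$, and less than $1/2$ for $|x|\ge R/2$. ∎

Define $\Phi$ to be $\max(\phi,\phi\circ F)$ on $O$, $\max(\phi,\phi\circ F^{-1})$ on $I$, and $\phi$ elsewhere on $B$. By Lemma 3.1, $\Phi=\phi$ near $\{|x|=2\}$ and near $\{|w|=1/R\}$. Hence $\Phi$ extends continuously to $\overline B$, vanishes exactly where $y=z=0$, and is strictly psh on $B\setminus\tilde C$.

For small $c>0$, the coordinates $y,z$ are uniformly small on $N=\{P\in B:\Phi<c\}$. Thus $F\colon N\cap O\to N\cap I$ is a biholomorphism preserving $\Phi$. Its graph is closed in $N\times N$: a point leaves $N$ as $|x|\to R$, and its image leaves $N$ as $|x|\to2$. Gluing by $F$ therefore gives a Hausdorff normal threefold $\mathcal N$.

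Every point of $\mathcal N$ has a representative with
$$|x|\le3,\qquad|w|\le1/3.\tag{6}$$
So $\Phi\colon\mathcal N\to[0,c)$ is proper. Its zero set $C$, the image of $\tilde C$, is a compact connected curve. We keep only the component of $\mathcal N$ containing $C$, and its preimage in $N$.

The exhaustion $1/(c-\Phi)$ is strictly psh off $C$, so $C$ is the maximal compact analytic subset. Contracting it gives a normal Stein threefold $Y$ with a point $o$ such that $Y\setminus\{o\}=\mathcal N\setminus C$ is smooth.

### 3.3. The open set

Put $\theta=\log|z|/\log|y|$ and
$$V=\{(x,y,z):|x|<R,\ 0<|y|<\delta,\ 0<|z|<\delta,\ \tfrac56<\theta<\tfrac{18}5\}.$$
Write the orbit of a point of $V$ as $f^i(x,y,z)=(a_i,a_{i+1},a_{i+2})$.

Suppose that $|a_{i-1}|<R$, $0<|a_i|<1$ and $|a_{i+1}|\le|a_i|^{4/5}$. Then $|a_{i+2}/a_i^3-1|\le2\epsilon R$, so
$$\bigl|\log|a_{i+2}|-3\log|a_i|\bigr|\le1.\tag{7}$$
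As long as (7) holds, $3^{-k}\log|a_{2k+1}|$ and $3^{-k}\log|a_{2k+2}|$ stay within $1/2$ of $\log|y|$ and $\log|z|$, respectively. For small $\delta$, each ratio $\log|a_{i+1}|/\log|a_i|$ is then close to $\theta$ or $3/\theta$, and so exceeds $4/5$. By induction, (7) holds for all $i\ge1$.

Consequently the limit
$$G=\lim_{k\to\infty}3^{-k}\bigl(\log|a_{2k+1}|,\ \log|a_{2k+2}|\bigr)$$
is uniform on $V$, and $G\colon V\to\mathbb R^2$ is pluriharmonic. With $M(s,t)=(t,3s)$, we have
$$G=(\log|y|,\log|z|)+O(1),\qquad G\circ f^i=M^iG\ \text{ on }V\cap f^{-i}(V).\tag{8}$$

Let $Q=(-1.01,-0.99)^2$. Since $M^2=3\,\mathrm{id}$, the rectangles $M^jQ$ have pairwise disjoint closures. Define disjoint open sets
$$D_j=\{P\in N:(x,y,z)\in V,\ G\in M^jQ\},\qquad j\ge0.$$
For small $\delta$, (8) shows that $D_0=\emptyset$, and that on each $D_j$ the value of $\theta$ is within $1/10$ of $1$ or of $3$.

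We claim that
$$F(D_j\cap O)=D_{j+1}\cap I.\tag{9}$$
If $P\in D_j\cap O$, then $\theta\circ f=3/\theta+o(1)$ at $P$. So $f(x,y,z)\in V$, and (8) gives $F(P)\in D_{j+1}$.

Conversely, let $P\in N\cap O$ with $F(P)\in D_{j+1}$. The last coordinate $z'$ of $F(P)$ satisfies $|z'|\ge|z|^{3.1}$ and $z'=y^3(1+o(1))+O(|z|^4)$. Hence $|y|^3=|z'|(1+o(1))$. So $(x,y,z)\in V$, and (8) gives $P\in D_j$. This proves (9).

Let $D\subset Y\setminus\{o\}$ be the image of $\bigcup D_j$. By (9), it is the open set obtained by gluing the $D_j$ in a chain. The maps $M^{-j}G$ on $D_j$ define a pluriharmonic map $\hat G\colon D\to Q$.

On each $D_j$, the values $|y|$ and $|z|$ are bounded below, and $\theta$ stays away from the endpoints of its range in $V$. Therefore, for compact $Q'\subset Q$, $c'<c$ and $R'<R$,
$$\{P\in D_j:\hat G\in Q',\ \Phi\le c',\ |x|\le R',\ |w|\le\tfrac13\}\quad\text{is compact.}\tag{10}$$

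### 3.4. $D$ is an increasing union of Stein open sets

Let $D^{(j)}$ be the image of $D_1\cup\dots\cup D_j$. These open sets increase to $D$.

Define $\chi$ to be $\max\{0,(R-|x|)^{-1}-(R-1)^{-1}\}$ on $D_j$, and zero on $D_i$ for $i<j$. Since $|x|<1$ on $I$, this is a well-defined continuous psh function on $D^{(j)}$. Let $\sigma\ge0$ be a convex exhaustion of $Q$. Then
$$\frac1{c-\Phi}+\sigma\circ\hat G+\chi$$
is strictly psh on $D^{(j)}$.

Each point of $D^{(j)}$ has a representative in some $D_i$, $i\le j$, with $|w|\le1/3$, and with $|x|\le3$ unless $i=j$. By (10), the function above is an exhaustion. So $D^{(j)}$ is Stein.

### 3.5. $D$ is not Stein

Let $Q'\subset Q$ be a compact neighborhood of $(-1,-1)$, and put
$$K=\{P\in D:\Phi=c/2,\ \hat G\in Q'\}.$$
By (8), $\sup_{D_j}\Phi\to0$ as $j\to\infty$. So $K$ meets only finitely many $D_j$, and it is compact by (6) and (10).

For large $k$, put $j=2k$ and $t=\exp(-3^k)$. The key identity is
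$$f(x,t,t)=(t,t,t^3)\quad\text{for all }x.$$
Moreover, the whole line $\{(w,t,t,t^3):w\in\mathbb C\}$ lies in $\mathcal U$. Define $\Sigma_k\subset D$ as follows:

- in $D_i$ with $i\le j$, by the condition $f^{j-i}(x,y,z)\in\mathbb C\times\{(t,t)\}$;
- in $D_{j+1}$, by the condition $(x,y,z)=(t,t,t^3)$;
- in $D_i$ with $i>j+1$, as the empty set.

These definitions agree under (9). For $i<j$ this holds because $F$ covers $f$, and for $i=j$ it follows from the key identity. The piece in $D_{j+1}$ does not meet $O$.

Thus $\Sigma_k$ is a closed analytic subset of $D$. It has no isolated points, since locally it is either part of a line or is defined by two equations in a threefold.

By (8), $\hat G$ has on $\Sigma_k$ the constant value
$$M^{-j-1}G(t,t,t^3)=(-1,-1)+O(3^{-k}).$$
For large $k$, it follows that $\Sigma_k\cap\{\Phi=c/2\}\subset K$. By (6) and (10), the set $\Sigma_k\cap\{\Phi\le c/2\}$ is compact. It contains the point $p_k=(0,t,t,t^3)\in D_{j+1}$, and $\Phi(p_k)\to0$.

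Let $h\in\mathcal O(D)$ and $\eta>0$. The strictly psh function $|h|^2+\eta\Phi$ has no local maximum on $\Sigma_k$. So its maximum on $\Sigma_k\cap\{\Phi\le c/2\}$ is attained in $K$. Letting $\eta\to0$ gives
$$|h(p_k)|\le\max_K|h|.$$
Since $p_k\to o\notin D$, the holomorphic hull of $K$ is not compact.

Finally, replace $D$ by $D\cap\{\Phi<3c/4\}\Subset Y$. The arguments of §§3.4–3.5 still apply. Each $p_k$ lies in one of the finitely many components that meet $K$, so one component contains infinitely many $p_k$. That component is a non-Stein increasing union of Stein open sets. The point $o$ is singular, because no such set exists in a Stein manifold [DG]. This proves Theorem B. ∎

## 4. Proof of Theorem C

We embed a thickened non-Stein surface in a projective family and then pass to a cone. The passage to the cone is suggested in [Col, §6].

### 4.1. A surface inside a projective family

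Let $\hat E\to\{|w|<1\}$ be the smooth surface glued from the charts $(z/w^n,\,w^{n+1}/z)$, $n\in\mathbb Z$. Its fiber over $0$ is a chain of rational curves $C_n$, where $C_n$ has coordinate $s_n=z/w^n$. The map $(z,w)\mapsto(zw,w)$ generates a free, properly discontinuous action. The quotient is the Tate curve, a projective family over the disk.

Let $\xi$ be a coordinate on $\mathbb P^1$. Blow up $\hat E\times\mathbb P^1$ along the disjoint smooth curves $\{s_n=2^n\xi\}\subset C_n\times\mathbb P^1$, and call the result $\hat P$. The map
$$T(z,w,\xi)=(zw,w,\xi/2)$$
permutes these curves, so it acts on $\hat P$. The quotient $P=\hat P/\langle T\rangle$ is a blow-up of a projectivized rank two bundle over the Tate curve. It is therefore a smooth threefold, projective over the disk.

Put $u=2w$ and $\zeta=z/\xi$, and restrict everything to $B=\{|u|<3/2\}$. Let $\Delta'=\{|\xi-1|<1/4\}$. Over $\Delta'$, the $n$th center is $\{u=0,\ \zeta/u^n=1\}$.

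Hence $\hat P$ contains an open set $M\times\Delta'$, where the surface $M$ is the union of the charts
$$M_n=\{(u,\eta)\in B\times\mathbb C:1+u\eta\ne0\},\qquad\zeta=u^n(1+u\eta),\qquad n\ge0.$$
These charts are glued over $u\ne0$, where each equals $(B\setminus0)\times\mathbb C^*$. The disks $2^{-i}\Delta'$, $i\in\mathbb Z$, are disjoint. So $M\times\Delta'$ embeds as an open subset of $P$.

**Lemma 4.1.** *Each $M^{(l)}=M_0\cup\dots\cup M_l$ is Stein. For small $\rho>0$, the set $M\cap\{|u|<\rho\}$ is Stein.*

*Proof.* Define positive integers
$$e_k=1+k+\sum_{n<k}(k-n)e_n,\qquad d_k=1+\sum_{n<k}e_n\qquad(k\ge0).$$
Then $d_k\le e_k$ and $e_{k+1}=2e_k+d_k\le3e_k$. For $\gamma\in\{0,32\}$, put
$$h_\gamma=\frac1{u\zeta}\prod_{n=0}^{l}\Bigl(1-\frac{u^n(1+\gamma u)}\zeta\Bigr)^{e_n}.$$
For the second assertion, take $l=\infty$ and $\rho<1/3$, so that the product converges.

Fix $k\le l$, and write $\zeta=u^ks$ and $s=1+u\eta$. Extracting $-u^{n-k}/s$ from each factor with $n<k$ gives
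$$h_\gamma=\pm\,s^{-d_k}\Bigl(\frac{\eta-\gamma}s\Bigr)^{e_k}E,\tag{11}$$
where
$$E=\prod_{n<k}(1+\gamma u-u^{k-n}s)^{e_n}\prod_{k<n\le l}\Bigl(1-\frac{u^{n-k}(1+\gamma u)}s\Bigr)^{e_n}.$$
Thus $h_\gamma$ is holomorphic on every chart of the surface under consideration.

Suppose that $0<|u|<\rho$ and $|\zeta|\le|u|^{-1/2}$. Choose the largest $k\le l$ with $|s|\le|u|^{-1/2}$. Then either $k=l$ or $|s|>|u|^{1/2}$. Since $\sum_{n<k}e_n\le e_k$, and $e_n\le3^{n-k}e_k$ for $n>k$, we get
$$|E|\ge\exp(-C|u|^{1/2}e_k)\ge2^{-e_k}$$
for small $\rho$. Now (11) gives
$$\max(|h_0|,|h_{32}|)\ge\beta^{e_k},\qquad\beta=\begin{cases}\frac14|u|^{-1/2}&\text{if }|s|>2,\\[2pt]\frac18\max(|\eta|,|\eta-32|)&\text{if }|s|\le2.\end{cases}\tag{12}$$
In both cases $\beta\ge2$ if $\rho\le1/64$. The estimate also holds at the points of $M_k$ with $u=0$, where $s=1$.

We claim that $(u,\zeta,h_0,h_{32})$ is a proper map to the product of the base disk and $\mathbb C^3$. Take a sequence whose image converges.

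- If $u\to0$, then (12) bounds $k$ and $\beta$. So eventually $|s|\le2$, and $\eta$ is bounded. A subsequence converges in one chart $M_k$.
- If $u\to u_0\ne0$, we need only exclude $\zeta\to0$. For finite $l$, this would force $h_0\to\infty$. For $l=\infty$, it would force $k\to\infty$, contradicting (12).

The map is injective over $u\ne0$. Its other fibers are compact analytic subsets of a disjoint union of affine lines. So it is a finite map to a Stein manifold, and its source is Stein. ∎

### 4.2. The cone

Embed $P$ as a closed submanifold of $B\times\mathbb P^a$ over $B$. Let $Y$ be the normalization of the corresponding cone in $B\times\mathbb C^{a+1}$, with coordinates $(u,v)$. Then $Y$ is a normal Stein fourfold, and $\{v\ne0\}$ is a principal $\mathbb C^*$-bundle over $P$. Let $W_0$ be its restriction to $M\times\Delta'$.

A principal $\mathbb C^*$-bundle over a Stein manifold is Stein [MM]. By Lemma 4.1, $W_0$ is therefore an increasing union of Stein open sets. The sets $W_0\cap\{|u|<\rho\}$ and $W_0\cap\{u\ne0\}$ are also Stein, so $W_0$ is locally Stein in $Y$. Both properties pass to the connected open set
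$$W=W_0\cap\{|u|<5/4,\ \|v\|<2\}\Subset Y.$$

Consider the closed disks $\{|u|\le1,\ \eta=0,\ \xi=1\}\subset M_n\times\Delta'$. On the $n$th disk $\zeta=u^n$, so all the boundaries lie in the compact torus $\{|u|=|\zeta|=1,\ \xi=1\}$. The centers leave every compact set, since the $n$th center lies only in the chart $M_n$.

Lift each disk to $W_0$. After multiplying the lift by a zero-free holomorphic function, we may assume $\|v\|=1$ on its boundary. By the maximum principle, the lifted disks lie in $W$. Their boundaries lie in one compact subset of $W$, while their centers leave every compact subset. So $W$ is not holomorphically convex. This proves Theorem C. ∎
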